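\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Twisted Flows and the Dimension of the Spectrum]
{Twisted Flows on the Torus\\ and the Dimension of the Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spectral measures of typical special flows over rotations, under piecewise smooth roofs, have a local dimension at spectrally almost every frequency, and that this dimension is a universal continuous function of the frequency and of the jumps of the roof. For almost all exchanges of three intervals we compute it to first order: at a small frequency $\alpha$ it equals $2|\alpha|+O(\alpha^2\log^4|\alpha|)$. For von Neumann's flow we derive that the spectrum, although singular, has full Hausdorff dimension, with local dimensions ranging over the whole unit interval.
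\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be the rotation of $\T=\R/\Z$ by an irrational number $\theta$. By a \emph{roof} we mean a piecewise $C^2$ function $r$ on $\T$, bounded away from zero, whose discontinuities lie among given points $\beta=(\beta_1,\dots,\beta_k)$. Its \emph{jump vector} $c\in\R^k$ has entries $c_i=r(\beta_i-)-r(\beta_i+)$. The special flows over $R$ under such roofs include two of the oldest examples of weak mixing. One is von Neumann's flow \cite{vN32}, whose roof has a single jump. The other is the suspension of an exchange of three intervals, studied by A.~Katok and A.~Stepin \cite{KS67}, whose jump vector is $(1,-1)$. All these flows have singular spectrum \cite{FL04}; see also \cite{ILM99} and \cite{Be26}.

The size of a singular measure $\sigma$ near a point $\lambda$ is described by the lower and upper limits, as $\varepsilon\to0$, of
$$
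\frac{\log\sigma([\lambda-\varepsilon,\lambda+\varepsilon])}{\log\varepsilon}\,.
$$
These are the lower and upper local dimensions. When they agree we write $d(\sigma,\lambda)$ for their value. The measure is \emph{exact dimensional} if $d(\sigma,\cdot)$ exists and is constant almost everywhere.

For translation flows of higher genus the local dimensions were bounded from below by A.~Bufetov and B.~Solomyak \cite{BS18} in genus two, and in all genera by G.~Forni \cite{F22} and then by Bufetov and Solomyak \cite{BS21}.

\begin{theorem}\cite{F22}\label{thm:Forni}
For almost every translation flow in a stratum of genus $g\geq2$, the lower local dimensions of the spectral measures of smooth functions of zero average are bounded below by a positive constant which depends only on the stratum.
\end{theorem}

A.~Avila, G.~Forni and P.~Safaee \cite{AFS23} extended this result to interval exchanges which are not of rotation class. For those of rotation class, such as exchanges of three intervals, they showed that weak mixing is only logarithmic.

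These results give bounds, but not values. The lower local dimension at a given frequency can be expressed by a pointwise Lyapunov exponent of the twisted cocycle \cite{BS20}. However, a singular spectral measure lives on a Lebesgue null set of frequencies, on which the Oseledets theorem for the natural invariant measure gives no information.

In this paper we study the local dimension at \emph{spectrally} typical frequencies, in genus one. Let $e(x)=\exp(2\pi\imath x)$. For $a\in\R^k$ we set
$$
\psi_{a,\beta}(x)=\sum_{i=1}^k a_i\Bigl(\{x-\beta_i\}-\frac12\Bigr),\qquad
V_ah=e(-\psi_{a,\beta})\,h\circ R\,,\quad h\in L^2(\T)\,.
$$

\begin{theorem}\label{thm:main}
For every $k\geq1$ there exists a continuous function $D=D_k:\R^k\to[0,1]$ such that the following holds for almost all $(\theta,\beta)\in\T\times\T^k$.
\begin{enumerate}
\item For every roof, with jump vector $c$, and every square-integrable function $f$ on the space of the special flow, the spectral measure $\sigma_f$ satisfies
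$$
d(\sigma_f,\lambda)=D(\lambda c)\,,\quad\text{for $\sigma_f$-almost all }\lambda\in\R\,.
$$
\item For every $a\in\R^k$, all non-zero spectral measures of $V_a$ are exact dimensional, of dimension $D(a)$.
\end{enumerate}
If $a\notin\Z^k$, then $0<D(a)<1$. If $a\in\Z^k$, then $D(a)=0$ when $\sum a_i=0$, and $D(a)=1$ otherwise.
\end{theorem}

Our second result computes $D$ to first order at the origin. Fix $c\in\R^k$. For $b\in\T^k$ let $\Psi_b$ be a primitive of $\psi_{c,b}$. For $A\in\R$ let $d_n$ be the Fourier coefficients of $e(A\Psi_b)$, and let
\begin{equation}\label{eq:H}
H(A,b)=-\sum_{n\in\Z}|d_n|^2\log|d_n|^2\,,\qquad
E(c)=\frac{12}{\pi^2}\int_{\T^k}\int_0^\infty H(A,b)\,\frac{dA}{A^2}\,db\,.
\end{equation}

\begin{theorem}\label{thm:slope}
For every $c\in\R^k\setminus\{0\}$ we have $0<E(c)<\infty$ and
$$
D(\lambda c)=E(c)\,|\lambda|+O(\lambda^2\log^4|\lambda|)\,,\quad\text{as }\lambda\to0\,.
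$$
For two opposite jumps, $E(1,-1)=2$.
\end{theorem}

We state the consequences for the two classical examples. Let $\Vert\alpha\Vert$ be the distance of $\alpha\in\T$ from $0$.

\begin{corollary}\label{cor:IET}
There exists a continuous function $\Delta:\T\to[0,1)$, which vanishes only at $0$, such that for almost every exchange of three intervals with permutation $(3\,2\,1)$ and every $f\in L^2$ we have $d(\sigma_f,\alpha)=\Delta(\alpha)$ for $\sigma_f$-almost all $\alpha\in\T$. Moreover,
$$
\Delta(\alpha)=2\Vert\alpha\Vert+O(\Vert\alpha\Vert^2\log^4\Vert\alpha\Vert)\,.
$$
In particular, the maximal spectral type on functions of zero average vanishes on all sets of Hausdorff dimension zero, but charges sets of arbitrarily small Hausdorff dimension.
\end{corollary}

Thus no uniform bound as in Theorem~\ref{thm:Forni} holds for three intervals, even almost everywhere, and the corollary gives the exact rate at which it fails.

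\begin{corollary}\label{cor:vN}
For almost every rotation and every roof with exactly one non-zero jump, the local dimension of the maximal spectral type of the special flow has essential range $[0,1]$. In particular the spectrum, which is singular, is not carried by any set of Hausdorff dimension less than~$1$.
\end{corollary}

\begin{remark}
Our results fall short of a closed formula for $D$, and they are confined to genus one. We use the eigenfunctions of the linear flow in Lemma~\ref{lemma:pure} and the Denjoy--Koksma inequality in section~\ref{sec:res}. Neither has a counterpart in higher genus, where we compute no value of the dimension.
\end{remark}

The proof of Theorem~\ref{thm:main} combines the renormalization of twisted flows, as in \cite{F22}, with M.~Hochman's fractal distributions \cite{Ho10}. We show that the tangent measures of $\sigma_f$ are dominated by spectral measures of twisted flows on Haar distributed tori. The twist along closed curves, whose distribution we cannot control, only translates the spectrum and therefore does not affect the dimension.

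The proof of Theorem~\ref{thm:slope} counts resonances, an idea which goes back to L.~Levitov \cite{Le90} in the physics of critical random matrices. There a resonance couples two levels. Here it is caused by a large partial quotient of $\theta$ and couples a whole arithmetic progression of levels. It is notable that the outcome for three intervals agrees to first order with the value $1-(1-a)^2$ proposed by E.~Bogomolny and O.~Giraud \cite{BG11} for the Ruijsenaars--Schneider ensemble with coupling $a$.

\smallskip
The paper is organized as follows. In section~\ref{sec:twisted} we define twisted flows on marked tori and prove a compactness lemma. In section~\ref{sec:tangent} we describe the tangent measures of spectral measures. In section~\ref{sec:res} we compute the contribution of one convergent of $\theta$ at small frequency, and in section~\ref{sec:integral} we evaluate $E(1,-1)$. The main results are proved in section~\ref{sec:proofs}. General facts on fractal distributions and on Gaussian estimation are collected in section~\ref{sec:facts}.

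\section{Twisted Flows on Marked Tori}\label{sec:twisted}

A \emph{marked torus} is a triple $M=(w,w',v)$, where $w,w'\in\R^2$ satisfy $\det(w,w')=1$ and $v\in(\T^2)^k$, taken modulo the action of $SL(2,\Z)$. Marked tori form a homogeneous space $\cH$ of the group $SL(2,\R)\ltimes(\R^2)^k$. The Teichm\"uller flow
$$
g_s(w,w',v)=(e^sw,e^{-s}w',v)
$$
is ergodic for the Haar probability measure \cite{BM81}. We say that $M$ has \emph{no connections} if $w$ has irrational slope and the points $v_i$ lie on distinct orbits of the linear flow generated by $w$. This holds almost everywhere. We set
$$
M_{\theta,\beta}=\bigl((\theta,1),\,(-1,0),\,((\beta_i+\theta,0))_{i}\bigr)\,.
$$
Two marked tori are \emph{parallel} if one is obtained from the other by applying some $g_s$ and by adding multiples of $w$ to $w'$ and to the $v_i$. These operations, together with $(\theta,\beta)$, give local coordinates on a set of full measure. Hence a Borel property shared by parallel tori holds almost everywhere on $\cH$ if and only if it holds at $M_{\theta,\beta}$ for almost all $(\theta,\beta)$. Parallel tori have asymptotic forward orbits, up to a shift of time. Therefore the forward orbit of $M_{\theta,\beta}$ equidistributes for almost all $(\theta,\beta)$.

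\begin{definition}
A \emph{twisting} of charge $a\in\R^k$ over $M$ is a tensor product $L_1\otimes\dots\otimes L_k$, where $L_i$ is a Hermitian line bundle over $\T^2\setminus\{v_i\}$ with a unitary connection of curvature $2\pi\imath\,a_i\,dp_2\wedge dp_1$.
\end{definition}

Fix a smooth real $1$-form $\omega_0$ on $\T^2\setminus\{0\}$ with $d\omega_0=dp_2\wedge dp_1$. Flat unitary line bundles on a once-punctured torus are given by constant real $1$-forms modulo integral ones. Every twisting is therefore isomorphic to the trivial bundle with the connection
\begin{equation}\label{eq:normal}
\nabla=d+2\pi\imath\,\omega\,,\qquad\omega=\sum_i a_i\,\omega_0(\cdot-v_i)+\eta\,,
\end{equation}
where $\eta$ is a constant form with coefficients in $[0,1]$. For $z\in\R^2$, parallel transport along segments defines a unitary operator on square-integrable sections,
$$
(\Gamma_zh)(p)=e\Bigl(\int_p^{p+z}\omega\Bigr)\,h(p+z)\,.
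$$
The \emph{twisted flow} is the unitary group $W_t=\Gamma_{tw}$. We write $\sigma_h$ for its spectral measures, so that $\langle W_th,h\rangle=\int e(t\xi)\,d\sigma_h(\xi)$.

A change of $\eta$ translates the spectrum, and $g_s$ dilates it. The group $W_t$ does not involve $w'$. Moving $v_i$ along a segment in the direction $w$ changes $L_i$, outside of that segment, only by a flat bundle. Hence, for a given charge, the maximal spectral types over parallel tori differ by affine maps of $\R$.

The basic example is the suspension of $V=\zeta V_a$, with $|\zeta|=1$. Use the coordinates $p=(x+\theta y,y)$ on $M_{\theta,\beta}$, and glue the trivial bundle over $\T\times[0,1]$ by the rule $h(\cdot,1)=Vh(\cdot,0)$. With $B=\sum a_i$, the operators
\begin{equation}\label{eq:susp}
\nabla_w=\partial_y\,,\qquad\nabla_{w'}=-(\partial_x+2\pi\imath By)
\end{equation}
are compatible with the gluing away from the marked points. They define a twisting of charge $a$, with one factor $L_i$ for each term of $\psi_{a,\beta}$. Its twisted flow is the suspension of $V$, whose maximal spectral type is the periodic lift of that of $V$.

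The next lemma is a form of H.~Helson's purity law \cite{He86}.

\begin{lemma}\label{lemma:pure}
For every $a\in\R^k$ there exist constants $d^-(a)\leq d^+(a)$ with the following property. For almost all $M\in\cH$, for every twisting of charge $a$ over $M$ and every $h\in L^2$, the lower and upper local dimensions of $\sigma_h$ are almost everywhere equal to $d^-(a)$ and $d^+(a)$.
\end{lemma}

\begin{proof}
We use throughout that if $\nu\ll\sigma$, then $\nu$ and $\sigma$ have the same local dimensions $\nu$-almost everywhere, by differentiation of measures. It is thus enough to consider a measure $\sigma$ of maximal spectral type.

For $n\in\Z^2$, multiplication by $e(n\cdot p)$ conjugates $W_t$ to $e(t\,n\cdot w)W_t$. The class of $\sigma$ is therefore invariant under translation by $n\cdot w$. So is, modulo $\sigma$, every sublevel set of the lower or upper local dimension. The spectral projection of such a set commutes with all multiplication operators, hence it is the multiplication by the indicator function of a subset of $\T^2$. It also commutes with $W_t$, so it is trivial if $w$ has irrational slope.

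The two local dimensions are therefore constant $\sigma$-almost everywhere. The constants are Borel functions of $M$, independent of $\eta$ and invariant under $g_s$. We conclude by ergodicity.
\end{proof}

Let $\Sigma=\{v_i+tw:\ |t|\leq1,\ 1\leq i\leq k\}$. We call a section $h$ \emph{$\ell$-regular} if it is absolutely continuous on almost all lines of direction $w$, and on almost all segments of direction $w'$ which avoid $\Sigma$, and if the norms of $h$, $\nabla_wh$ and $\nabla_{w'}h$ in $L^2(\T^2\setminus\Sigma)$ are at most $\ell$. The spectral measures of such sections have bounded mass and bounded second moment, so they form a relatively compact family.

Let $\cP$ be the space of probability measures on $[-1,1]$. We define $\cK_\ell\subset\R^k\times\cH\times\cP$ to be the set of triples $(a,M,\nu)$ for which there exist $a_n\to a$, $M_n\to M$, and $\ell$-regular sections $h_n$ of twistings of charge $a_n$ over $M_n$, such that $\sigma_{h_n}$ converges weakly to a measure $\tau\geq\nu$. By a diagonal argument $\cK_\ell$ is closed.

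\begin{lemma}\label{lemma:compact}
If $(a,M,\nu)\in\cK_\ell$ and $M$ has no connections, then $\nu\leq\sigma_h$ for some square-integrable section $h$ of a twisting of charge $a$ over $M$.
\end{lemma}

\begin{proof}
We put the twistings in the form \eqref{eq:normal} and pass to a subsequence along which all the data converge. Parallel transport along almost every segment then converges, so the twisted flows converge strongly. It remains to show that $(h_n)$ is relatively compact in $L^2(\T^2)$.

Since $M$ has no connections, there exists $s_0>0$ such that, for $n$ large, every segment $[p,p+4s_0w'_n]$ meets $\Sigma_n$ at most once. One of the two segments $[p,p\pm s_0w_n']$ then avoids $\Sigma_n$, for almost all $p$. The Sobolev inequality on that segment gives
$$
|h_n(p)|^2\leq C\int_{-s_0}^{s_0}\bigl(|h_n|^2+|\nabla_{w'_n}h_n|^2\bigr)(p+sw_n')\,ds\,.
$$
For $0<s<s_0$ the set $\Sigma_n+[-s,s]w_n'$ meets each segment $[p-s_0w_n',p+s_0w_n']$ in a set of parameter length at most $2s$. By Fubini's theorem the integral of $|h_n|^2$ over this set is at most $C\ell^2s$. Outside of it, $\Gamma_{sw_n'}h_n-h_n$ is an integral of $\nabla_{w_n'}h_n$. Hence
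$$
\Vert\Gamma_{sw_n'}h_n-h_n\Vert\leq C\ell\sqrt s\,,\qquad\Vert\Gamma_{tw_n}h_n-h_n\Vert\leq\ell\,|t|\,.
$$
It follows that $h_n$ is within $C\ell\sqrt\varepsilon$ of its image under
$$
\varepsilon^{-2}\int_0^\varepsilon\int_0^\varepsilon\Gamma_{tw_n}\Gamma_{sw_n'}\,ds\,dt\,.
$$
For fixed small $\varepsilon$ these are integral operators whose kernels are uniformly bounded and converge almost everywhere. They converge in norm to a compact operator, and the lemma follows.
\end{proof}

\section{Tangent Measures}\label{sec:tangent}

The scenery of a measure, its tangent distributions, and fractal distributions are recalled in section~\ref{sec:facts}. In this section we fix $(\theta,\beta)$ such that the forward orbit of $M_{\theta,\beta}$ equidistributes and $\theta$ is of Roth type. Almost all pairs have these properties. We write $S_n$ for Birkhoff sums over $R$, and $\hat K(\xi)=\int K(t)e(t\xi)\,dt$. Throughout, $F(x)=e(jx)$ with $j\in\Z$.

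We first choose generators for the spectrum of the special flow. After a linear change of time, which does not change the product $\lambda c$, we may assume that $\int r=1$. Let $\tilde r=1+\psi_{c,\beta}$. The function $r-\tilde r$ is continuous and piecewise $C^2$, so its Fourier coefficients are $O(n^{-2})$. Since $\theta$ is of Roth type, $r=\tilde r+u\circ R-u$ with $u$ continuous. Moreover, by the Denjoy--Koksma inequality,
\begin{equation}\label{eq:disc}
S_n\tilde r=n+O(|n|^{1/10})\quad\text{uniformly on }\T\,.
\end{equation}
For a bounded function $K$ of compact support let
$$
f_K(x,y)=\sum_{n\in\Z}K\bigl(S_n\tilde r(x)-u(x)-y\bigr)\,F(R^nx)\,,\qquad0\leq y<r(x)\,.
$$
As $K$ and $F$ vary, these functions span a dense subspace. The flow acts on them by translating $K$. Convolving, we find $|\hat K_1|^2\sigma_{f_{K_2}}=|\hat K_2|^2\sigma_{f_{K_1}}$ for all $K_1$, $K_2$. Hence there is a Radon measure $m$ on $\R$, which depends on $F$, such that
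$$
\sigma_{f_K}=|\hat K|^2m\,.
$$
The choice $K(t)=e^{-t}1_{[0,1]}(t)$ shows that $(1+\xi^2)^{-1}m$ is finite.

We treat two cases together. In the \emph{flow case}, $m$ is the measure just defined, and to $\lambda\in\R$ we associate the charge $a=\lambda c$. In the \emph{operator case}, $a$ is given and $m$ is the periodic lift of the spectral measure of $F$ for $V_a$.

In both cases, given $\lambda$, let $V=e(-\lambda)V_a$ and let $\mu$ be the periodic lift of the spectral measure of $F$ for $V$. The formula
$$
h_K(x,y)=\sum_{n\in\Z}K(n-y)\,V^nF(x)
$$
defines a section of the suspension of $V$, and $\sigma_{h_K}=|\hat K|^2\mu$ by Poisson summation. For $N\geq1$ let $m_N$ be the image of $m$ under $\xi\mapsto N(\xi-\lambda)$, and let $\mu_N$ be the image of $\mu$ under $\xi\mapsto N\xi$.

\begin{lemma}\label{lemma:compare}
For all $\lambda\in\R$ and $\kappa\in C^\infty_c(\R)$ we have, as $N\to\infty$,
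$$
\Vert\hat\kappa\Vert_{L^2(\mu_N)}=(1+o(1))\,\Vert\hat\kappa\Vert_{L^2(m_N)}+O(N^{-9/10})\,.
$$
\end{lemma}

\begin{proof}
In the operator case $\mu_N=m_N$. In the flow case let $K(t)=N^{-1}\kappa(t/N)$ and $K_\lambda(t)=e(-\lambda t)K(t)$. The two norms in the statement are $\Vert h_K\Vert$ and $\Vert f_{K_\lambda}\Vert$. Put $G=\sum_nK(n)V^nF$. We have $V^nF=e(-\lambda S_n\tilde r)F\circ R^n$. The sums involved have $O(N)$ terms and $K'=O(N^{-2})$, so by \eqref{eq:disc}, uniformly,
$$
f_{K_\lambda}(x,y)=e\bigl(\lambda(u(x)+y)\bigr)G(x)+O(N^{-9/10})\,,\qquad h_K(x,y)=G(x)+O(N^{-1})\,.
$$
It remains to compare the norms of $G$ in $L^2(r\,dx)$ and in $L^2(dx)$. Since $VG-G=O(N^{-1})$, we have $|G|\circ R^i=|G|+O(i/N)$. We average the identity $\int r|G|^2=\int(r|G|^2)\circ R^i$ over $0\leq i<n=\lfloor N^{1/10}\rfloor$ and obtain
$$
\Vert G\Vert_{L^2(r\,dx)}=\Vert G\Vert_{L^2(n^{-1}S_nr\,dx)}+O(N^{-9/10})\,.
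$$
Finally, $n^{-1}S_nr\to1$ uniformly.
\end{proof}

\begin{lemma}\label{lemma:tangent}
There exists a universal sequence $(\ell_p)_{p\geq1}$ such that, in both cases, the following holds for $m$-almost all $\lambda$. Every tangent distribution of $m$ at $\lambda$ is the second marginal of a probability measure $Q$ on $\cH\times\cP$ such that
\begin{enumerate}
\item the first marginal of $Q$ is the Haar measure, and the second is a fractal distribution;
\item for all $p\geq1$ the set $\{(M,\nu):(a,M,\nu)\in\cK_{\ell_p(1+|B|)}\}$ has $Q$-measure at least $1-2/p$, where $B=\sum a_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=e^s$, $M_s=g_sM_{\theta,\beta}$ and $Z_N=m_N([-1,1])$. The scenery $\nu_s$ is the restriction of $m_N/Z_N$ to $[-1,1]$. For $m$-almost all $\lambda$ we have $Z_N\geq N^{-11/10}$ for all large $N$, and all tangent distributions are fractal distributions (Theorem~\ref{thm:FD}). Given one of them, we pass to a subsequence along which $S^{-1}\int_0^S\delta_{(M_s,\nu_s)}\,ds$ converges. The limit $Q$ satisfies (1).

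Let $\sigma=(1+(\xi-\lambda)^2)^{-1}m$ and $\phi(s)=-\log\sigma([\lambda-e^{-s},\lambda+e^{-s}])$. The function $\phi$ is non-decreasing on $\R$, and $\phi(S)-\inf\phi\leq2S$ for $S$ large. Call $s$ \emph{good} if $\phi(s)-\phi(s')\leq p(s-s')$ for all $s'<s$. By the rising sun lemma the good $s$ have lower density at least $1-2/p$. For good $s\geq0$ we have
$$
m_N([-\xi,\xi])\leq2\xi^{p+2}Z_N\,,\quad\text{for all }\xi\geq1\,.
$$
Hence $\int|\hat\kappa|^2dm_N\leq C(\kappa,p)Z_N$ for every $\kappa\in C_c^\infty(\R)$. By Lemma~\ref{lemma:compare} and the lower bound on $Z_N$,
\begin{equation}\label{eq:same}
Z_N^{-1}\int|\hat\kappa|^2\,d(\mu_N-m_N)\to0\,,\quad\text{as $s\to\infty$ through good values.}
\end{equation}

Now fix $\kappa$ supported in $(-1,1)$ with $|\hat\kappa|\geq1$ on $[-1,1]$. Write $h[\kappa]=Z_N^{-1/2}h_K$, where $K(t)=N^{-1}\kappa(t/N)$, and regard it as a section over $M_s$. It is smooth outside of the set $\Sigma$ of $M_s$, and its spectral measure is $|\hat\kappa|^2\mu_N/Z_N$. Away from its discontinuities, $\partial_xV^nF=2\pi\imath(j-Bn)V^nF$. By \eqref{eq:susp} we thus have
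$$
\nabla_{Nw}h[\kappa]=-h[\kappa']\,,\qquad\nabla_{w'/N}h[\kappa]=2\pi\imath\Bigl(B\,h[t\kappa]-\frac jN\,h[\kappa]\Bigr)\,.
$$
By \eqref{eq:same} for $\kappa$, $\kappa'$ and $t\kappa$, the section $h[\kappa]$ is $\ell_p(1+|B|)$-regular for all large good $s$, with $\ell_p$ depending only on $p$.

By polarization of \eqref{eq:same} with the translates of $\kappa$, the difference of the Fourier transforms of $\sigma_{h[\kappa]}$ and of $|\hat\kappa|^2m_N/Z_N$ tends to zero pointwise. Both families are tight, and the second dominates $\nu_s$. Therefore every limit $(M,\nu)$ of $(M_s,\nu_s)$ along good values $s\to\infty$ satisfies $(a,M,\nu)\in\cK_{\ell_p(1+|B|)}$. This proves (2).
\end{proof}

\begin{lemma}\label{lemma:D}
For all $a\in\R^k$ we have $d^-(a)=d^+(a)$, and their common value $D(a)$ is continuous in $a$. In both cases, $d(m,\lambda)=D(a)$ for $m$-almost all $\lambda$.
\end{lemma}

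\begin{proof}
Suppose that $Q$ satisfies property (1) of Lemma~\ref{lemma:tangent} and that $(a,M,\nu)\in\bigcup_\ell\cK_\ell$ for $Q$-almost all $(M,\nu)$. Since $M$ is Haar distributed, Lemmas~\ref{lemma:pure} and~\ref{lemma:compact} show that almost every $\nu$ has lower and upper local dimensions $d^-(a)$ and $d^+(a)$. On the other hand almost every $\nu$ is exact dimensional, by Theorem~\ref{thm:FD}. Hence $d^-(a)=d^+(a)$, and this number is the dimension of the second marginal of $Q$.

The operator case provides such a measure $Q_a$ for every $a$, so $D$ is well defined. In both cases all tangent distributions at almost every $\lambda$ have dimension $D(a)$, hence $d(m,\lambda)=D(a)$ by Theorem~\ref{thm:FD}.

Let $a_n\to a$, and let $Q$ be the limit of a subsequence of $(Q_{a_n})$. The sets $\cK_\ell$ are closed and increase with $\ell$, and the fractal distributions form a closed set. So $Q$ satisfies the assumptions of the first paragraph. Since the dimension is continuous on fractal distributions, $D(a_n)\to D(a)$ along the subsequence, hence along the whole sequence.
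\end{proof}

\section{Resonances}\label{sec:res}

We fix $c\in\R^k$ and write $\psi=\psi_{c,\beta}$. Constants depend only on $c$. Let $p_j/q_j$ be the convergents of $\theta$, and let
$$
\delta_j=q_j\theta-p_j\,,\qquad y_j=q_j|\delta_j|\in(0,1)\,,\qquad b^{(j)}=q_j\beta\in\T^k\,.
$$
We omit the index $j$ when it is fixed. Recall that $1/(2q_{j+1})<|\delta|<1/q_{j+1}$, and that any $q$ consecutive points of an orbit of $R$ are more than $1/(2q)$ apart.

The first lemma solves the cohomological equation for $\psi$, up to an error whose Birkhoff sums stay bounded until the next convergent.

\begin{lemma}\label{lemma:cohom}
Let $\mathcal B$ be the set of $x\in\T$ such that $qx$ is within $y$ of some $b_i$. Then
\begin{equation}\label{eq:Sq}
S_q\psi(x)=\psi_{c,b}(qx)+O(y)\,,\quad\text{for }x\notin\mathcal B\,.
\end{equation}
Moreover, we can write $\psi=\tilde u\circ R-\tilde u+\rho$ with $\tilde u(x)=u(x)+\Psi_b(qx)/(q\delta)$, where
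$$
|u(x+z)-u(x)|\leq C\ \text{ for }|z|\leq2/q\,,\qquad|S_n\rho|\leq C(1+|n\delta|)\ \text{ for all }n\in\Z\,.
$$
\end{lemma}

\begin{proof}
We have $\sum_{0\leq n<q}\psi(x+np/q)=\psi_{c,b}(qx)$ and $|n\theta-np/q|<|\delta|$. If $x\notin\mathcal B$, no point $x+np/q$ is within $|\delta|$ of a discontinuity of $\psi$. This gives \eqref{eq:Sq}.

Let $u=-q^{-1}\sum_{0\leq n<q}S_n\psi$, so that $u\circ R-u=\psi-q^{-1}S_q\psi$. For $n\leq q$ the function $S_n\psi$ has slope $O(q)$ and a bounded number of bounded jumps on every interval of length $2/q$. This gives the bound on $u$. By definition,
$$
\rho(x)=\frac1q\Bigl(S_q\psi(x)-\frac1\delta\int_{qx}^{qx+\delta}\psi_{c,b}\Bigr)\,.
$$
Thus $\rho=O(|\delta|)$ outside of $\mathcal B$ by \eqref{eq:Sq}, and $\rho=O(1/q)$ everywhere by the Denjoy--Koksma inequality. Since $qR^ix=qx+i\delta$ and $y=q|\delta|$, an orbit segment of length $n$ has at most $Cq(1+n|\delta|)$ points in $\mathcal B$. The bound on $S_n\rho$ follows.
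\end{proof}

Let $t>0$ be small, let $L=\log(1/t)$, and let $\mu$ be the spectral measure of the constant function $1$ for $V_{tc}$. Put $A=t/(q\delta)$, let $d_n$ be the Fourier coefficients of $e(-A\Psi_b)$, and consider the probability measure on $\R$
$$
\nu_j=\sum_{n\in\Z}|d_n|^2\,\mathrm{Dirac}(n\delta)\,.
$$
Its entropy is $H(t/y,b)$, because $H$ is even in $A$. By Parseval's identity,
\begin{equation}\label{eq:moment}
\sum_n n^2|d_n|^2=A^2\Vert\psi_{c,b}\Vert^2_{L^2}\leq CA^2\,.
\end{equation}
It follows that $H$ is continuous, that $H(A,b)\leq C\log(2+|A|)$, and that $H(A,b)\leq CA^2\log(1/|A|)$ for $|A|\leq1/2$. In particular $E(c)<\infty$. If $c\neq0$, then $H>0$ almost everywhere, so $E(c)>0$.

We compare $\mu$ and $\nu_j$ by means of the estimation error $\cR(\cdot,\varepsilon)$ defined in section~\ref{sec:facts}. Its square is the rate at which a measure gains entropy at the scale $\varepsilon$. Let
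$$
I_j=\Bigl(\frac1{Lq_{j+1}},\frac1{Lq_j}\Bigr]\,.
$$

\begin{lemma}\label{lemma:ladder}
For $t$ small, for all sufficiently large $j$ and all $\varepsilon\in I_j$,
$$
|\cR(\mu,\varepsilon)-\cR(\nu_j,\varepsilon)|\leq CtL^2\,.
$$
\end{lemma}

\begin{proof}
We use Lemma~\ref{lemma:stable} with the above value of $L$. Note that for every $\gamma>0$ we have $e^{-\gamma L^2}\leq t^2$ when $t$ is small.

Let $Uh=h\circ R$. Multiplication by $e(-t\tilde u)$ conjugates $V_{tc}$ to $V'=e(-t\rho)U$. So $\mu$ is the spectral measure for $V'$ of
$$
h(x)=f(x)\,g(qx)\,,\qquad f=e(-tu)\,,\quad g=e(-A\Psi_b)\,.
$$
Since $|\delta|<L\varepsilon$, Lemma~\ref{lemma:cohom} gives $\Vert (V')^n-U^n\Vert\leq CtL(1+\varepsilon|n|)$. We may therefore replace $V'$ by $U$, at the cost $CtL^2$.

Let $f_0$ be the part of the Fourier series of $f$ with frequencies $|i|<q/2$. We have $\Vert f(\cdot+z)-f\Vert\leq Ct$ for $0\leq z\leq2/q$. The average of $|e(iz)-1|^2$ over these $z$ is at least $1$ when $|i|\geq q/2$, hence $\Vert f-f_0\Vert\leq Ct$. Let $g_0$ be the part of the Fourier series of $g$ with frequencies $|n|\leq1/(8y)$. By \eqref{eq:moment}, $\Vert g-g_0\Vert\leq Cy|A|=Ct$. Since $|g|=1$ and the integers $i+nq$ with $|i|<q/2$ are distinct, $f_0(x)g_0(qx)$ is within $Ct$ of $h$ in $L^2$. We may replace $h$ by this function, normalized, at the cost $CtL$.

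The resulting spectral measure is a convolution $\kappa*\nu'$ on $\T$. Here $\kappa$ is carried by the points $i\theta$ with $|i|<q/2$, which are more than $1/(2q)$ apart, and $\nu'$ is the normalized restriction of $\nu_j$ to $[-1/(8q),1/(8q)]$. Revealing the atom of $\kappa$ can only decrease the estimation error, so $\cR(\kappa*\nu',\varepsilon)\geq\cR(\nu',\varepsilon)$. Conversely, since $\varepsilon\leq1/(Lq)$, that atom is the one nearest to the observation, unless the Gaussian variable satisfies $|Z|\geq L/8$. Subtracting the nearest atom and applying an estimator for $\nu'$ bounded by $L$, we get
$$
\cR(\kappa*\nu',\varepsilon)\leq\cR(\nu',\varepsilon)+e^{-L^2/4}+2L\,\mathbb P(|Z|\geq L/8)^{1/2}\,.
$$
Finally we replace $\nu'$ by $\nu_j$, at the cost $CtL$.
\end{proof}

\begin{lemma}\label{lemma:step}
For $t$ small and all sufficiently large $j$, with $Q_j=q_{j+1}/q_j$,
$$
\Bigl|\int_{I_j}\cR(\mu,\varepsilon)^2\,\frac{d\varepsilon}\varepsilon-H\Bigl(\frac t{y_j},b^{(j)}\Bigr)\Bigr|
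\leq CtL^2\log(1+tLQ_j)+Ct^2L^4(1+\log Q_j)\,.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:moment} the second moment of $\nu_j$ is at most $Ct^2/q^2$. The estimators $G=0$ and $G(\xi)=\xi/\varepsilon$ therefore give
\begin{equation}\label{eq:Rbound}
\cR(\nu_j,\varepsilon)\leq\min\Bigl(1,\frac{Ct}{q\varepsilon}\Bigr)\,.
\end{equation}
Its integral over $I_j$ against $d\varepsilon/\varepsilon$ is at most $C\log(1+tLQ_j)$. By Lemma~\ref{lemma:ladder},
$$
|\cR(\mu,\varepsilon)^2-\cR(\nu_j,\varepsilon)^2|\leq CtL^2\,\cR(\nu_j,\varepsilon)+Ct^2L^4\quad\text{on }I_j\,,
$$
so we may replace $\mu$ by $\nu_j$ in the statement.

The integral of $\cR(\nu_j,\varepsilon)^2\,d\varepsilon/\varepsilon$ over $(0,\infty)$ is the entropy of $\nu_j$, by Theorem~\ref{thm:IMMSE}. The scales above $I_j$ contribute at most $Ct^2L^2$, by \eqref{eq:Rbound}. For the scales below $I_j$ we have $\varepsilon<2|\delta|/L$. Rounding the observation to the nearest multiple of $\delta$ gives
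$$
\cR(\nu_j,\varepsilon)^2\leq4\,\mathbb E\bigl[Z^2;\ |Z|\geq|\delta|/(2\varepsilon)\bigr]\,,
$$
so these scales contribute at most $t^2$.
\end{proof}

\section{The Entropy Integral}\label{sec:integral}

For $c=(1,-1)$, the function $\psi_{c,(b_1,b_2)}$ is a translate of $1_{[0,b)}-b$, where $b=\{b_1-b_2\}$. In this section $H(A,b)$ denotes the corresponding entropy. We write $\Phi(z)=-z^2\log z^2$, which is non-negative on $[-1,1]$.

\begin{lemma}\label{lemma:sinc}
We have
$$
\int_\R\Phi\Bigl(\frac{\sin x}x\Bigr)\Bigl(\frac1{x^2}+\frac23\Bigr)\,dx=\frac{8\pi}9\,.
$$
\end{lemma}

\begin{proof}
Let
$$
l(x)=\log\frac{\sin^2x}{x^2}\,,\qquad P(x)=-\frac{\sin^2x}{3x^3}-\frac{\sin x\cos x}{3x^2}\,.
$$
By differentiation,
$$
P'=\frac{\sin^2x}{x^4}+\frac23\,\frac{\sin^2x}{x^2}-\frac1{3x^2}\,,\qquad
l'P=\frac23\Bigl(\frac{\sin^2x}{x^2}+\frac{\sin^2x}{x^4}-\frac1{x^2}\Bigr)\,.
$$
The integrand in the statement is $-lP'-l/(3x^2)$. The product $lP$ tends to zero at infinity and at all multiples of $\pi$, so the integral equals $\int l'P-\frac13\int l/x^2$.

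We have $\int\sin^2x/x^2=\pi$. The function $P+2/(3x)$ is smooth and vanishes at infinity, and integrating its derivative gives $\int(\sin^2x/x^4-1/x^2)=-2\pi/3$. Hence $\int l'P=2\pi/9$.

The function $(1-e^{2\imath z})/z$ is outer in the upper half-plane, as a ratio of two functions with values in half-planes. Poisson's formula at $z=\imath y$ gives
$$
\log\frac{\sinh y}y-y=\frac y{2\pi}\int_\R\frac{l(x)}{x^2+y^2}\,dx\,.
$$
Dividing by $y$ and letting $y\to0$, we find $\int l/x^2=-2\pi$. The integral is thus $2\pi/9+2\pi/3$.
\end{proof}

\begin{lemma}\label{lemma:integral}
We have
$$
\int_0^1\int_0^\infty H(A,b)\,\frac{dA}{A^2}\,db=\frac{\pi^2}6\,.
$$
\end{lemma}

\begin{proof}
Let $\Psi$ be the primitive of $1_{[0,b)}-b$ with $\Psi(0)=0$, and index the coefficients by $d_n=\int_0^1e(A\Psi(x)+nx)\,dx$. The phase has slopes $u=n+A(1-b)$ and $v=n-Ab$, and $bu+(1-b)v=n$. Hence
$$
d_n=\frac{e(bu)-1}{2\pi\imath}\Bigl(\frac1u-\frac1v\Bigr)\,,\qquad|d_n|=\frac{|A\sin(\pi bu)|}{\pi|uv|}\,.
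$$
Let $J_n=\int_0^1\int_\R\Phi(|d_n|)\,A^{-2}dA\,db$. Then $J_{-n}=J_n$, and twice the integral in the statement is $\sum_nJ_n$. All integrands are non-negative, so the rearrangements below are legitimate.

For $n=0$ we have $|d_0|=|\sin x/x|$ with $x=\pi Ab(1-b)$. Since $\int_0^1b(1-b)\,db=1/6$,
$$
J_0=\frac\pi6\int_\R\Phi\Bigl(\frac{\sin x}x\Bigr)\frac{dx}{x^2}\,.
$$

For $n\geq1$ we use the variables $t=bu$ and $s=nu/A$. They satisfy
$$
s-t=\frac{uv}A\,,\qquad s(s-n)=\frac{n^2uv}{A^2}\,,\qquad\frac ts=\frac{bA}n\,,\qquad\frac{n-t}{s-n}=\frac{(1-b)A}n\,.
$$
The last two identities determine $(A,b)$ from $(t,s)$. They also show that, up to null sets, the region $0<b<1$ corresponds to the region where exactly one of $t$, $s$ lies in $(0,n)$. The Jacobian is $\partial(t,s)/\partial(A,b)=nuv/A^2$, so that
$$
\frac{dA\,db}{A^2}=\frac{|s(s-n)|}{n^3(s-t)^2}\,ds\,dt\,,\qquad|d_n|=\frac{|\sin\pi t|}{\pi|s-t|}\,.
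$$
Therefore
$$
J_n=\frac1{n^3}\iint_{\R^2}\Phi\Bigl(\frac{\sin\pi t}{\pi(s-t)}\Bigr)\,s(s-n)\bigl(1_{(0,n)}(t)-1_{(0,n)}(s)\bigr)\frac{ds\,dt}{(s-t)^2}\,.
$$
We now sum over the translations $(t,s)\mapsto(t+i,s+i)$, $i\in\Z$, to reduce to $0<t<1$. The polynomial $\sum_{i=0}^{n-1}(x+i)(x+i-n)$ equals $n(x^2-x)$ plus a constant. The weight thus sums to $n\,\Omega(s)$, where
$$
\Omega(s)=(s^2-s)-(\{s\}^2-\{s\})=2\sum_{i\geq1}(s-i)_++2\sum_{i\leq0}(i-s)_+\,.
$$
It follows that $J_n=J_1/n^2$, with
$$
J_1=\int_0^1\int_\R\Phi\Bigl(\frac{\sin\pi t}{\pi(s-t)}\Bigr)\,\Omega(s)\,\frac{ds\,dt}{(s-t)^2}\,.
$$
In the term of index $i$ of $\Omega$ put $z=\sin(\pi t)/(\pi(i-t))$ and $\xi=(i-t)/(s-t)\in(0,1)$. The integral in $s$ becomes
$$
2\int_0^1(1-\xi)\,\Phi(z\xi)\,\frac{d\xi}\xi=\frac13\Phi(z)+\frac59z^2\,.
$$
As $i$ and $t$ vary, $x=\pi(i-t)$ runs once over $\R$, and $z^2=\sin^2x/x^2$. Hence
$$
J_1=\frac1{3\pi}\int_\R\Phi\Bigl(\frac{\sin x}x\Bigr)dx+\frac59\,.
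$$
By Lemma~\ref{lemma:sinc} we conclude that
$$
\sum_nJ_n=J_0+\frac{\pi^2}3J_1=\frac\pi6\cdot\frac{8\pi}9+\frac{5\pi^2}{27}=\frac{\pi^2}3\,.\qedhere
$$
\end{proof}

\section{Proof of the Main Results}\label{sec:proofs}

We need the statistics of the pairs $(y_j,b^{(j)})$. For almost all $\theta$, by L\'evy's theorem $j^{-1}\log q_j\to\pi^2/(12\log2)$, and by a theorem of W.~Bosma, H.~Jager and F.~Wiedijk \cite{BJW83} the sequence $(y_j)$ is distributed on $(0,1)$ with density $\chi(y)/\log2$, where $\chi(y)=\min(1,(1-y)/y)$.

For fixed $\theta$ and $n\in\Z^k\setminus\{0\}$ the functions $\beta\mapsto e(q_j\,n\cdot\beta)$ are orthogonal. By the strong law for bounded orthogonal sequences, their averages with any fixed bounded weights tend to zero almost everywhere. So for almost all $(\theta,\beta)$ and every bounded continuous function $G$ on $(0,1)\times\T^k$,
\begin{equation}\label{eq:stat}
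\lim_{J\to\infty}\frac1{\log q_J}\sum_{j<J}G(y_j,b^{(j)})=\frac{12}{\pi^2}\int_{\T^k}\int_0^1G(y,b)\,\chi(y)\,dy\,db\,.
\end{equation}
Both $1/y_j$ and $q_{j+1}/q_j$ are at most $\mathsf a_{j+1}+2$, where $\mathsf a_j$ are the partial quotients. By the ergodic theorem for the Gauss map, \eqref{eq:stat} thus extends to continuous functions with $|G|\leq C\log(2/y)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D$ be the continuous function of Lemma~\ref{lemma:D}. Every spectral measure of the special flow, or the lift of one of $V_a$, is a countable sum of mutually singular measures, each absolutely continuous with respect to one of the measures $m$ of section~\ref{sec:tangent}. Statements (1) and (2) therefore follow from Lemma~\ref{lemma:D}.

If $a\in\Z^k$, then $V_ah$ is a constant multiple of $e(-Bx)\,h\circ R$. This operator has discrete spectrum if $B=0$ and Lebesgue spectrum otherwise, which gives the values of $D$ on $\Z^k$.

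Let $a\notin\Z^k$. Suppose that $D(a)=0$, or that $D(a)=1$. By Theorem~\ref{thm:FD}, the second marginal of the measure $Q_a$ of Lemma~\ref{lemma:D} is then concentrated on the Dirac mass, or on the Lebesgue measure. By Lemma~\ref{lemma:compact}, for almost all $(\theta,\beta)$ the operator $V_a$ has an eigenvector in the first case, and a non-zero absolutely continuous spectral measure in the second.

By \eqref{eq:stat}, for every $b\in\T^k$ there is a subsequence along which $(y_j,b^{(j)})\to(0,b)$. Along it composition with $R^{q_j}$ tends strongly to the identity, and by \eqref{eq:Sq} the operators $V_a^{q_j}$ converge weakly to the scalar
$$
z(b)=\int_\T e(-\psi_{a,b}(x))\,dx\,.
$$
An eigenvector would force $|z(b)|=1$. This is false when the $b_i$ are distinct, since $e(-\psi_{a,b})$ then has a jump. An absolutely continuous spectral measure would force $z(b)=0$ for all $b$, by the Riemann--Lebesgue lemma. Up to a constant factor and to the sign of the indices, the Fourier coefficients of $z$ at the points $n\in\Z^k$ with $\sum n_i=0$ are the products $\prod_i\gamma_i(n_i)$, where $\gamma_i$ is the sequence of Fourier coefficients of $e(-a_i\{x\})$. No $\gamma_i$ vanishes identically, and $\gamma_i$ vanishes nowhere if $a_i\notin\Z$. So one of these products is non-zero. Hence $0<D(a)<1$.
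\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
By complex conjugation $D$ is even, so let $\lambda=t>0$. For almost all $(\theta,\beta)$ the measure $\mu$ of section~\ref{sec:res} has exact dimension $D(tc)$. By Theorem~\ref{thm:IMMSE} and Lemma~\ref{lemma:stable}~(4),
$$
D(tc)=\lim_{J\to\infty}\frac1{\log q_J}\sum_{j<J}\int_{I_j}\cR(\mu,\varepsilon)^2\,\frac{d\varepsilon}\varepsilon\,.
$$
We insert Lemma~\ref{lemma:step}. By the ergodic theorem for the Gauss map, the asymptotic mean of $\log(1+tLq_{j+1}/q_j)$ is at most
$$
C\sum_{n\geq1}n^{-2}\log\bigl(1+tL(n+2)\bigr)\leq CtL^2\,.
$$
Together with \eqref{eq:stat} this gives
$$
D(tc)=\frac{12}{\pi^2}\int_{\T^k}\int_0^1H(t/y,b)\,\chi(y)\,dy\,db+O(t^2L^4)\,.
$$
Now $\chi=1$ on $(0,1/2]$, and $\int_{1/2}^\infty H(t/y,b)\,dy\leq Ct^2L$ by the bounds which follow \eqref{eq:moment}. We may thus integrate over $y\in(0,\infty)$ with weight $1$. The substitution $A=t/y$ turns the main term into $tE(c)$. Finally, $E(1,-1)=2$ by Lemma~\ref{lemma:integral}.
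\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:IET}]
Let $l_1,l_2,l_3$ be the lengths of the intervals. By symmetry we may assume that $l_3<l_1$. The first return map to the union of the first two intervals is the rotation by $\theta=(l_2+l_3)/(l_1+l_2)$. The return time is $2$ on an arc of relative length $l_3/(l_1+l_2)$, and $1$ elsewhere. This change of parameters is a local diffeomorphism.

The suspension of the interval exchange with constant roof $1$ is therefore a special flow over $R$ with jump vector $(1,-1)$. Its maximal spectral type is the periodic lift of that of the interval exchange. The function $\Delta(\alpha)=D_2(\alpha,-\alpha)$ is $1$-periodic, since $V_{(\alpha+1,-\alpha-1)}$ is a constant multiple of $V_{(\alpha,-\alpha)}$. The properties of $\Delta$ follow from Theorems~\ref{thm:main} and~\ref{thm:slope}.

By ergodicity the maximal spectral type on functions of zero average has no atom at $0$. Its local dimension is thus positive almost everywhere, so it vanishes on sets of dimension zero. By Rokhlin's lemma it has full support. For every $\epsilon>0$ it therefore charges the set where its local dimension is less than $\epsilon$, which has Hausdorff dimension at most $\epsilon$.
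\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vN}]
The maximal spectral type of an aperiodic flow has full support in $\R$. If the jump is $c\neq0$, the continuous function $\lambda\mapsto D_1(\lambda c)$ takes the value $0$ at $0$ and the value $1$ at $1/c$. Its essential range is therefore $[0,1]$. A set which carries the measure has positive mass where the local dimension exceeds $1-\epsilon$, so its Hausdorff dimension is at least $1-\epsilon$. Since $D_1(\lambda c)<1$ outside of a countable set, we also recover that the spectrum is singular.
\end{proof}

\section{Fractal Distributions and Gaussian Estimation}\label{sec:facts}

We collect here the general results used above.

Let $m$ be a Radon measure on $\R$ and let $\lambda$ be in its support. The \emph{scenery} $\nu_s\in\cP$ is the image under $\xi\mapsto e^s(\xi-\lambda)$ of the normalized restriction of $m$ to $[\lambda-e^{-s},\lambda+e^{-s}]$. The \emph{tangent distributions} of $m$ at $\lambda$ are the weak limit points of $S^{-1}\int_0^S\delta_{\nu_s}\,ds$ as $S\to\infty$. The \emph{fractal distributions} are the probability measures on $\cP$ which are invariant under magnification and have the quasi-Palm property of \cite{Ho10}. We only use the following facts. They are due to Hochman \cite{Ho10}, except for (3), which is due to A.~K\"aenm\"aki, T.~Sahlsten and P.~Shmerkin \cite{KSS15a}, \cite{KSS15b}. See also the account in \cite{KSS15a}, section~3.

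\begin{theorem}\label{thm:FD}
\begin{enumerate}
\item If $P$ is a fractal distribution, then $P$-almost every $\nu$ is exact dimensional. One sets $\dim P=\int\dim\nu\,dP(\nu)$.
\item For every Radon measure $m$ and $m$-almost every $\lambda$, all tangent distributions at $\lambda$ are fractal distributions. The lower and upper local dimensions of $m$ at $\lambda$ lie between the infimum and the supremum of their dimensions.
\item The set of fractal distributions is weakly closed, and $\dim P$ is continuous on it.
\item The only fractal distribution of dimension $0$ is concentrated on the Dirac mass at $0$. The only one of dimension $1$ is concentrated on the normalized Lebesgue measure.
\end{enumerate}
\end{theorem}

Let now $\mu$ be a probability measure on $\R$ or on $\T$. Let $X$ have law $\mu$, and let $Z$ be an independent standard Gaussian variable. For $\varepsilon>0$ we define
$$
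\cR(\mu,\varepsilon)=\inf_G\bigl(\mathbb E\,|Z-G(X+\varepsilon Z)|^2\bigr)^{1/2}\,,
$$
where the \emph{estimator} $G$ runs over the real Borel functions on $\R$, or on $\T$. On the line, $\varepsilon^2\cR^2$ is the least mean square error in estimating $X$ from the \emph{observation} $X+\varepsilon Z$. The next statement is the formula of D.~Guo, S.~Shamai and S.~Verd\'u \cite{GSV05}, together with its consequence for dimension \cite{WV11}.

\begin{theorem}\label{thm:IMMSE}
Let $\mu$ be a probability measure on $\R$ with finite variance. Then
$$
\int_{\varepsilon_0}^\infty\cR(\mu,\varepsilon)^2\,\frac{d\varepsilon}\varepsilon
$$
is the mutual information of $X$ and $X+\varepsilon_0Z$. As $\varepsilon_0\to0$, it tends to the entropy of $\mu$ if $\mu$ is discrete. It equals $(d+o(1))\log(1/\varepsilon_0)$ if $\mu$ has compact support and exact dimension $d$.
\end{theorem}

We conclude with the stability properties of $\cR$.

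\begin{lemma}\label{lemma:stable}
Let $L\geq1$.
\begin{enumerate}
\item Restricting the infimum to estimators with $|G|\leq L$ increases $\cR$ by at most $e^{-L^2/4}$.
\item If $\mu$, $\mu'$ are the spectral measures of unit vectors $h$, $h'$ for the same unitary operator or group, then
$$
|\cR(\mu,\varepsilon)-\cR(\mu',\varepsilon)|\leq2L\Vert h-h'\Vert+e^{-L^2/4}\,.
$$
\item If $\mu$, $\mu'$ are the spectral measures of a unit vector $h$ for unitary operators $V$, $V'$ such that $\Vert V^n-(V')^n\Vert\leq\eta(1+\varepsilon|n|)$ for all $n\in\Z$, then
$$
|\cR(\mu,\varepsilon)-\cR(\mu',\varepsilon)|\leq CL(\eta+\varepsilon)+e^{-L^2/4}\,,\quad\text{for }\varepsilon\leq1\,.
$$
\item If $\tilde\mu$ is the lift of a measure $\mu$ on $\T$ to a fundamental interval whose endpoint is not an atom, then $\cR(\mu,\varepsilon)-\cR(\tilde\mu,\varepsilon)\to0$ as $\varepsilon\to0$.
\end{enumerate}
\end{lemma}

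\begin{proof}
Truncation at $\pm L$ is $1$-Lipschitz and moves $Z$ by at most $e^{-L^2/4}$ in $L^2$. This proves (1). From now on $|G|\leq L$.

The function $\varrho(\xi)=(\mathbb E|Z-G(\xi+\varepsilon Z)|^2)^{1/2}$ is bounded by $2L$. The error of $G$ for the spectral measure of $h$ is the norm of the image of $h$ under the operator associated with $\varrho$ by the functional calculus. This proves (2).

Let $\gamma$ be the square root of the Gaussian density. Let $a_0$ and $a_1$ be the $1$-periodizations of $\varepsilon^{-1/2}\gamma(\xi/\varepsilon)$ and of $\varepsilon^{-1/2}(\xi/\varepsilon)\gamma(\xi/\varepsilon)$. The Gaussian tails beyond $|\xi|=1/2$ contribute $O(L\varepsilon)$, so up to this amount the error of $G$ equals
$$
\Bigl(\int_\T\int_\T|a_1(y-\xi)-G(y)\,a_0(y-\xi)|^2\,d\mu(\xi)\,dy\Bigr)^{1/2}\,.
$$
This is the norm of $F_1-GF_0$ in the space of vector-valued square-integrable functions of $y\in\T$, where
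$$
F_i(y)=\sum_{n\in\Z}\varepsilon^{1/2}\phi_i(\varepsilon n)\,e(ny)\,V^{-n}h
$$
and $\phi_0$, $\phi_1$ are fixed Schwartz functions. By Parseval's identity, replacing $V$ by $V'$ changes $F_i$ in norm by at most
$$
\Bigl(\sum_n\varepsilon\,|\phi_i(\varepsilon n)|^2\,\eta^2(1+\varepsilon|n|)^2\Bigr)^{1/2}\leq C\eta\,.
$$
This proves (3).

Finally, the lifted observation determines the observation on $\T$. The converse holds unless the lifted observation leaves the fundamental interval, an event whose probability tends to zero. Statement (4) follows from (1), by letting $\varepsilon\to0$ and then $L\to\infty$.
\end{proof}

\begin{thebibliography}{KSS15b}

\bibitem[AFS23]{AFS23} A.~Avila, G.~Forni and P.~Safaee, Quantitative weak mixing for interval exchange transformations, {\it Geom. Funct. Anal.} {\bf 33} (2023), 1--56.

\bibitem[Be26]{Be26} P.~Berk, On disjointness of 3-IETs from mixing and lightly mixing systems, preprint, arXiv:2610.16657.

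\bibitem[BG11]{BG11} E.~Bogomolny and O.~Giraud, Eigenfunction entropy and spectral compressibility for critical random matrix ensembles, {\it Phys. Rev. Lett.} {\bf 106} (2011), 044101.

\bibitem[BJW83]{BJW83} W.~Bosma, H.~Jager and F.~Wiedijk, Some metrical observations on the approximation by continued fractions, {\it Indag. Math.} {\bf 45} (1983), 281--299.

\bibitem[BM81]{BM81} J.~Brezin and C.~C.~Moore, Flows on homogeneous spaces: a new look, {\it Amer. J. Math.} {\bf 103} (1981), 571--613.

\bibitem[BS18]{BS18} A.~I.~Bufetov and B.~Solomyak, The H\"older property for the spectrum of translation flows in genus two, {\it Israel J. Math.} {\bf 223} (2018), 205--259.

\bibitem[BS20]{BS20} \bysame, A spectral cocycle for substitution systems and translation flows, {\it J. Anal. Math.} {\bf 141} (2020), 165--205.

\bibitem[BS21]{BS21} \bysame, H\"older regularity for the spectrum of translation flows, {\it J. \'Ec. polytech. Math.} {\bf 8} (2021), 279--310.

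\bibitem[F22]{F22} G.~Forni, Twisted translation flows and effective weak mixing, {\it J. Eur. Math. Soc.} {\bf 24} (2022), 4225--4276 (arXiv:1908.11040).

\bibitem[FL04]{FL04} K.~Fr\k{a}czek and M.~Lema\'nczyk, A class of special flows over irrational rotations which is disjoint from mixing flows, {\it Ergodic Theory Dynam. Systems} {\bf 24} (2004), 1083--1095.

\bibitem[GSV05]{GSV05} D.~Guo, S.~Shamai and S.~Verd\'u, Mutual information and minimum mean-square error in Gaussian channels, {\it IEEE Trans. Inform. Theory} {\bf 51} (2005), 1261--1282.

\bibitem[He86]{He86} H.~Helson, Cocycles on the circle, {\it J. Operator Theory} {\bf 16} (1986), 189--199.

\bibitem[Ho10]{Ho10} M.~Hochman, Dynamics on fractals and fractal distributions, arXiv:1008.3731.

\bibitem[ILM99]{ILM99} A.~Iwanik, M.~Lema\'nczyk and C.~Mauduit, Piecewise absolutely continuous cocycles over irrational rotations, {\it J. London Math. Soc.} {\bf 59} (1999), 171--187.

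\bibitem[KSS15a]{KSS15a} A.~K\"aenm\"aki, T.~Sahlsten and P.~Shmerkin, Dynamics of the scenery flow and geometry of measures, {\it Proc. London Math. Soc.} {\bf 110} (2015), 1248--1280.

\bibitem[KSS15b]{KSS15b} \bysame, Structure of distributions generated by the scenery flow, {\it J. London Math. Soc.} {\bf 91} (2015), 464--494.

\bibitem[KS67]{KS67} A.~B.~Katok and A.~M.~Stepin, Approximations in ergodic theory, {\it Uspehi Mat. Nauk} {\bf 22} (1967), 81--106.

\bibitem[Le90]{Le90} L.~S.~Levitov, Delocalization of vibrational modes caused by electric dipole interaction, {\it Phys. Rev. Lett.} {\bf 64} (1990), 547--550.

\bibitem[vN32]{vN32} J.~von Neumann, Zur Operatorenmethode in der klassischen Mechanik, {\it Ann. of Math.} {\bf 33} (1932), 587--642.

\bibitem[WV11]{WV11} Y.~Wu and S.~Verd\'u, MMSE dimension, {\it IEEE Trans. Inform. Theory} {\bf 57} (2011), 4857--4879.

\end{thebibliography}
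\end{document}
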